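\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\title{Secular Coefficients and Random Multiplicative Functions\\ with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

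\begin{document}
\maketitle

\begin{abstract}
The coefficients of the holomorphic multiplicative chaos (HMC) are the limiting secular coefficients of the Circular $\beta$-Ensemble, and the partial sums of a Steinhaus random multiplicative function $f$ are their arithmetic counterpart. We multiply the terms of these sums by \emph{arbitrary} bounded weights, so that there is no Euler product and no chaos measure to work with. We show that the unweighted sums have the largest moments of real order $2q\ge2$, up to a constant, apart from one boundary exponent for the HMC. In particular the integers have a multiplicative Hardy--Littlewood majorant property for every real exponent $p\ge 2$. Throughout the subcritical phase every weighted sum is asymptotically a Gaussian mixture, and in the arithmetic setting it is Gaussian exactly when its weights satisfy a K\'atai-type condition. At the critical point we prove a central limit theorem from a bilinear estimate whose saving has the optimal exponent. This locates the Diophantine threshold for $\sum_{k\le x}f(k)e(k\alpha)$ in a theorem of Soundararajan and Xu. The proofs rest on a holomorphic hypercontractive inequality in Schatten classes.
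\end{abstract}

\section{Introduction}

Fix $\beta>0$, put $\theta=2/\beta$, and let $\cN_1,\cN_2,\dots$ be independent standard complex normal variables. Najnudel, Paquette and Simm \cite{NPS} introduced the holomorphic multiplicative chaos
\begin{equation}\label{eq:hmc}
\sum_{n\ge0}c_nz^n=\exp\Big(\sqrt\theta\sum_{k\ge1}\frac{\cN_k}{\sqrt k}z^k\Big).
\end{equation}
Its coefficient $c_n$ is the large-matrix limit of the $n$-th coefficient of the characteristic polynomial of the Circular $\beta$-Ensemble. Expanding \eqref{eq:hmc} writes $c_n$ as a sum over the cycle types $\mathbf m=(m_1,\dots,m_n)$ of permutations of $n$ symbols. Given any function $a$ of the cycle type with $|a|\le1$, we set
\begin{equation}\label{eq:cna}
c_n(a)=\sum_{\sum km_k=n}a(\mathbf m)\prod_{k=1}^n\frac{1}{m_k!}\Big(\sqrt{\theta/k}\,\cN_k\Big)^{m_k}.
\end{equation}
By \cite{JM}, this is the large-matrix limit of $\frac1{n!}\sum_{\pi\in S_n}a(\pi)\prod_{\gamma}\operatorname{Tr}U^{|\gamma|}$, where $\gamma$ runs over the cycles of $\pi$. The choice $a\equiv1$ gives $c_n$.

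Much is known about $c_n$. For $\theta<1$ it converges, after normalization, to a Gaussian variable whose variance is the mass of a Gaussian multiplicative chaos \cite{NPS,NPSV}. At $\theta=1$ it is typically smaller than its standard deviation \cite{NPS,SZ}, and its limit law was found in \cite{AN}. These results go through the product formula \eqref{eq:hmc}, which has no analogue for a general weight. It is therefore natural to ask whether the phase transition comes from that formula or only from the sizes of the terms. Moments of even integer order are largest when $a\equiv1$, by positivity. This says nothing about the orders between $2$ and $4$, and these are the ones that detect the subcritical phase when $\frac12\le\theta<1$. Our first result covers real orders.

\begin{theorem}\label{thm:hmcmom}
Let $\theta>0$, and let $q>1$ be real with $q\theta\ne1$. Then for $n\ge2$,
\[
\sup_{|a|\le1}\E|c_n(a)|^{2q}\;\asymp\;\E|c_n|^{2q}\;\asymp\;n^{q(\theta-1)+(q-1)\max(q\theta-1,0)},
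\]
with constants depending only on $\theta$ and $q$. If $q\theta=1$, the supremum is $O(n^{q(\theta-1)}(\log n)^{2q})$.
\end{theorem}

The same proof works over the integers. Let $f$ be a Steinhaus random multiplicative function: it is completely multiplicative, and the values $f(p)$ are independent and uniform on the unit circle.

\begin{theorem}[Majorant property]\label{thm:majorant}
For every real $q\ge1$, every $x\ge3$ and all complex numbers $a_k$ with $|a_k|\le1$,
\[
\E\Big|\sum_{k\le x}a_kf(k)\Big|^{2q}\ll_q x^q(\log x)^{(q-1)^2}.
\]
\end{theorem}

Harper \cite{H19} showed that the right side is the true order when $a_k\equiv1$. In terms of the Hardy spaces of Dirichlet series, Theorem \ref{thm:majorant} therefore says that
\[
\Big\|\sum_{k\le x}a_kk^{-s}\Big\|_{\mathcal H^p}\le C_p\Big\|\sum_{k\le x}k^{-s}\Big\|_{\mathcal H^p}\qquad(2\le p<\infty,\ |a_k|\le1).
\]
For general majorants such an inequality fails at every $p>2$ that is not an even integer \cite{Bac}. Green \cite{Gre} proved an additive version for the primes. For $1<q<2$, interpolation between integer values of $q$ gives only the exponent $q-1$ in place of $(q-1)^2$.

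\subsection{Limit laws in the subcritical phase}

Write $\cZ$ for a standard complex normal variable independent of everything else. For $V\ge0$, the characteristic function of $\sqrt V\cZ$ is $\E e^{-|\lambda|^2V/4}$. The next result says that, whatever the weight, the only departure from a Gaussian law comes from the first few variables.

\begin{theorem}\label{thm:hmclaw}
Let $0<\theta<1$, $\sigma^2=n^{\theta-1}$ and $V_{n,t}(a)=\sigma^{-2}\E[|c_n(a)|^2\mid\cN_1,\dots,\cN_t]$. For each $\lambda\in\C$, as $t$ runs through the powers of $2$,
\[
\lim_{t\to\infty}\limsup_{n\to\infty}\sup_{|a|\le1}\Big|\E e^{i\re(\bar\lambda c_n(a)/\sigma)}-\E e^{-|\lambda|^2V_{n,t}(a)/4}\Big|=0 .
\]
In particular, for any weights $a=a_n$, every subsequential limit of $c_n(a_n)/\sigma$ has the form $\sqrt V\cZ$.
\end{theorem}

Over the integers we can say exactly when $V$ is constant. Let $\cP$ be a set of primes such that, for some $0<\theta<1$,
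\[
\sum_{p\in\cP,\ u<p\le w}\frac1p\le\theta\log\frac{\log w}{\log u}+O(1)\qquad(2\le u\le w).
\]
An example is the set of primes outside one reduced residue class. Let $\cM$ be the set of integers all of whose prime factors lie in $\cP$.

\begin{theorem}\label{thm:katai}
Put $B=x(\log x)^{\theta-1}$. For each $x$, let $(a_k)$ be supported on $\cM\cap[1,x]$ with $|a_k|\le1$, and suppose that $B^{-1}\sum|a_k|^2\to s^2$. Then $B^{-1/2}\sum a_kf(k)$ has bounded moments of every order below $2/\theta$, and all its subsequential limits have the form $\sqrt V\cZ$. It converges in law to $s\cZ$ if and only if
\begin{equation}\label{eq:katai}
\sum_k a_{ck}\overline{a_{c'k}}=o(B)\qquad\text{for all coprime integers }c\neq c'.
\end{equation}
\end{theorem}

Condition \eqref{eq:katai} has the same shape as K\'atai's criterion \cite{Kat} for orthogonality to multiplicative functions. For multiplicative weights, mixed Gaussian limits were proved by Gorodetsky and Wong \cite{GW1,GW2}.

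\subsection{The critical point}

The set of all integers corresponds to $\theta=1$, where $\sum_{k\le x}f(k)$ is typically $o(\sqrt x)$ \cite{H20}. Condition \eqref{eq:katai} is then not enough for a central limit theorem, but a small bilinear saving is. Call an integer \emph{$y$-smooth} if all its prime factors are at most $y$, and \emph{$y$-rough} if none is.

Fix $0<\gamma<1$. For an integer $j\ge1$ put $y=\exp(2^j)$ and $Q=\exp(j^\gamma)$. Given $x$ and a sequence $(a_k)_{k\ge1}$, call $m$ \emph{$j$-regular} if the following holds for all powers of two $C,W\ge y/2$ with $x/Q\le mCW\le x$. The matrix $(a_{mcw})$, indexed by the $y$-rough integers $c\in(C,2C]$ and $w\in(W,2W]$, has operator norm at most
\[
Q^{-1}\sqrt{CW}/\log y .
\]
The trivial bound is $O(\sqrt{CW}/\log y)$, so the saving is about $\exp(-(\log\log y)^\gamma)$.

\begin{theorem}\label{thm:critical}
Let $\frac12<\gamma<1$. For each $x$ let $(a_k)_{k\ge1}$ satisfy $|a_k|\le1$. Assume:
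\begin{enumerate}
\item[(i)] $x^{-1}\sum_{k\le x}|a_k|^2\to s^2$, and $\sum_{ck,\,c'k\le x}a_{ck}\overline{a_{c'k}}=o(x)$ for all coprime $c\ne c'$;
\item[(ii)] there is $j_1$ such that, for all large $x$ and all $j\ge j_1$, the sum of $1/m$ over the $y$-smooth $m$ that are not $j$-regular is $O(j^{-3}\log y)$.
\end{enumerate}
Then $x^{-1/2}\sum_{k\le x}a_kf(k)$ converges in law to $s\cZ$. The statement is false for every $\gamma<\frac12$.
\end{theorem}

Write $e(u)=e^{2\pi iu}$, and $\|u\|$ for the distance from a real number $u$ to the nearest integer. Soundararajan and Xu \cite{SX} proved a central limit theorem for $\sum f(k)e(k\alpha)$ under the condition $\|r\alpha\|\gg\exp(-r^{1/50})$. They noted that some Diophantine condition is necessary and that theirs could be improved. We find the threshold.

\begin{theorem}\label{thm:dioph}
Let $\alpha$ be irrational, let $\eta>0$, and put $S_\alpha(x)=x^{-1/2}\sum_{k\le x}f(k)e(k\alpha)$.
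\begin{enumerate}
\item[(a)] If $\|r\alpha\|\ge\exp(-\exp((\log r)^{2-\eta}))$ for all large $r$, then $S_\alpha(x)$ converges in law to $\cZ$.
\item[(b)] If $\|r\alpha\|\le\exp(-\exp((\log r)^{2+\eta}))$ for infinitely many primes $r$, then $\liminf_{x\to\infty}\E|S_\alpha(x)|=0$, and the central limit theorem fails.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

The closest earlier result for general weights is the criterion of \cite{SX}, which is a fourth moment condition. It was applied to periodic weights by Schlitt \cite{Sch}. Harper, Soundararajan and Xu \cite{HSX} went beyond the fourth moment for short intervals, by conditioning on small primes and using the Euler product. Thresholds at the scale $\exp(\sqrt{\log\log x})$ were found for particular weights by Xu \cite{Xu} and Caich \cite{Cai}.

As in \cite{H13,NPS}, we treat the sum as a martingale in its largest prime or cycle. The new step is the control of the conditional variance. When the cycles of length about $t$ are revealed, its increment is bounded by the top singular value of a random matrix. That matrix is a holomorphic polynomial in the earlier variables. For any weights, its coefficients satisfy the norm bounds of a matrix with $t$ equal singular values, which gains a factor $t^{-(q-1)/q}$ in the Schatten class $S_{2q}$. Hypercontractivity loses a factor $t^{(q-1)\theta}$. The two balance exactly at $q\theta=1$.

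This needs the constant $q$ of Theorem \ref{thm:hyper}, whose scalar case is due to Weissler \cite{Wei}. The real inequality of Ball, Carlen and Lieb \cite{BCL} has the constant $2q-1$, which would reach only $\theta<\frac12$. We have not found Theorem \ref{thm:hyper} in the literature. Its proof uses divided differences, as in \cite{Zha}, and Lemma \ref{lem:mixed} is modelled on the computation of the relative entropy of entanglement of a pure state \cite{VP}.

We do not determine the low moments at the critical point, and our method does not give sharp results for real variables.

\begin{question}
Is $\E|\sum_{k\le x}a_kf(k)|\gg\sqrt x(\log\log x)^{-1/4}$ whenever $|a_k|=1$ for all $k$?
\end{question}

\begin{question}
Does the majorant property hold for Rademacher random multiplicative functions?
\end{question}

\subsection{Organization}

Section \ref{sec:hyper} proves the hypercontractive inequality. Section \ref{sec:variance} sets up a framework containing both models and estimates the conditional variance. Theorems \ref{thm:hmcmom} and \ref{thm:majorant} are proved in Section \ref{sec:moments}, and Theorems \ref{thm:hmclaw} and \ref{thm:katai} in Section \ref{sec:law}. Section \ref{sec:critical} proves the positive part of Theorem \ref{thm:critical}. Section \ref{sec:twists} proves its sharpness and Theorem \ref{thm:dioph}.

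\section{Hypercontractivity in Schatten classes}\label{sec:hyper}

From now on $\cP$ is a countable set of \emph{generators}, $\cM$ is the set of their finite products, and $\Omega(m)$ is the number of factors of $m\in\cM$, counted with multiplicity. The variables $f(p)$, $p\in\cP$, are independent and uniform on the unit circle, and $f$ is extended multiplicatively. We write $\|X\|_q$ for the $L^q$ norm of a random variable. For a matrix $U$ we write $\|U\|_{S_p}$ for the $\ell^p$ norm of its singular values, with $\|U\|_\HS$ and $\|U\|_\op$ for $p=2$ and $p=\infty$.

\begin{theorem}\label{thm:hyper}
Let $q\ge1$, and let $U_m$ be matrices of a common size, finitely many of them nonzero. Then
\[
\Big(\E\Big\|\sum_mf(m)U_m\Big\|_{S_{2q}}^{2q}\Big)^{1/q}\le\sum_mq^{\Omega(m)}\|U_m\|_{S_{2q}}^2 .
\]
\end{theorem}

\begin{lemma}\label{lem:mixed}
Let $M$ be positive definite, $0\le u\le1$ and $\delta=q-1\ge0$. Let $T$ be the positive operator $X\mapsto uMX+(1-u)XM$ on square matrices with the Hilbert--Schmidt inner product. Then
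\[
\langle C,T^\delta C\rangle\le\|M\|_{S_q}^\delta\|C\|_{S_{2q}}^2\qquad\text{for every matrix }C.
\]
\end{lemma}

\begin{proof}
Normalize so that $\|M\|_{S_q}=\|C\|_{S_{2q}}=1$, and put $R=CC^*$ and $R'=C^*C$. The case $\delta=0$ is trivial. If $\delta\ge1$, diagonalize $M$ and use the convexity of $x^\delta$. This bounds the left side by $u\tr(M^\delta R)+(1-u)\tr(M^\delta R')$, which is at most $1$ by H\"older's inequality.

If $0<\delta<1$, then $x^\delta=\int_0^\infty\frac{x}{x+s}\,d\nu(s)$, where $d\nu$ is a constant multiple of $s^{\delta-1}ds$. Differentiating in $x$ gives
\[
\int\frac{sx}{(x+s)^2}\,d\nu(s)=\delta x^\delta,\qquad\int\frac{x^3}{(x+s)^2}\,d\nu(s)=(1-\delta)x^q .
\]
Completing the square shows that, for every matrix $X$,
\[
\langle C,T(T+s)^{-1}C\rangle\le s^{-1}\langle X,TX\rangle+\|C-X\|_\HS^2 .
\]
Take $X=s(R+s)^{-1}C$. Then $XX^*=s^2R(R+s)^{-2}$, $X^*X=s^2R'(R'+s)^{-2}$ and $\|C-X\|_\HS^2=\tr R^3(R+s)^{-2}$. Integrating against $\nu$ and using H\"older's inequality,
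\[
\langle C,T^\delta C\rangle\le\delta\big(u\tr(MR^\delta)+(1-u)\tr(MR'^\delta)\big)+(1-\delta)\tr R^q\le1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
By Minkowski's inequality and induction on the number of variables, it suffices to treat a polynomial $F(z)=\sum_kz^kU_k$ in one variable. We pad the matrices to be square and induct on the degree, the case of degree $0$ being trivial.

For $\eps>0$ let $h=\tr(FF^*+\eps)^q$, a smooth function of $z$. Fix $z$ and choose bases in which $F(z)$ is diagonal with entries $\sqrt{\lambda_a}$. Put $C=F'(z)$. Let $\phi(x)=(x+\eps)^q$ and $g(x)=x\phi'(x)$, and write square brackets for divided differences. The second order expansion of a trace function gives
\[
\tfrac14\Delta h=\sum_{a,b}|C_{ab}|^2\big(\phi'(\lambda_a)+\lambda_b\,\phi'[\lambda_a,\lambda_b]\big)=\sum_{a,b}|C_{ab}|^2g[\lambda_a,\lambda_b].
\]
Since $g'(x)\le q^2(x+\eps)^{q-1}$, we have
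\[
g[\lambda_a,\lambda_b]\le q^2\int_0^1\big(u(\lambda_a+\eps)+(1-u)(\lambda_b+\eps)\big)^{q-1}du .
\]
Lemma \ref{lem:mixed} with $M=\operatorname{diag}(\lambda_a+\eps)$ now yields
\begin{equation}\label{eq:levi}
\Delta h\le4q^2h^{1-1/q}\|F'\|_{S_{2q}}^2 .
\end{equation}
Let $y(r)^q$ be the mean of $h$ on the circle $|z|=r$, and let $w(r)=\sum_kq^kr^{2k}\|U_k\|^2_{S_{2q}}$. Average \eqref{eq:levi} over this circle. Apply H\"older's inequality, and then the induction hypothesis to $z\mapsto F'(rz)$. We obtain
\[
\frac1r\big(r(y^q)'\big)'\le4q^2y^{q-1}\sum_{k\ge1}q^{k-1}k^2r^{2k-2}\|U_k\|_{S_{2q}}^2=qy^{q-1}\,\frac1r(rw')' .
\]
The left side is at least $qy^{q-1}(ry')'/r$, so $(ry')'\le(rw')'$. Integrating twice from $0$ gives $y(1)-y(0)\le w(1)-w(0)$. As $\eps\to0$ we have $y(0)\to w(0)$, and the claim follows.
\end{proof}

We also use the real inequality of Weissler \cite{Wei} for the Poisson kernel, in its tensorized form. If $H=\sum_{(c,c')=1}H_{c,c'}f(c)\overline{f(c')}$ is a finite scalar sum and $\tau=\max(1,q-1)$, then
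\begin{equation}\label{eq:weissler}
\|H\|_q^2\le\sum\tau^{\Omega(c)+\Omega(c')}|H_{c,c'}|^2 .
\end{equation}

\section{The conditional variance}\label{sec:variance}

\subsection{A common setting}

Give each generator a size $\ell(p)\ge\frac12$ and a weight $v(p)>0$, with finitely many generators below any given size. Extend $\ell$ additively and $v$ multiplicatively to $\cM$. We assume that, for some $\theta>0$ and $A\ge2$,
\begin{align}
\sum_{t<\ell(p)\le t+1}v(p)&\le\frac{A}{1+t}&&(t\ge0),\label{S1}\\
\sum_{s<\ell(p)\le t}v(p)&\le\theta\log(t/s)+A&&(1\le s\le t),\label{S2}\\
v(p)&\le\min\big(1-1/A,\,Ae^{-\ell(p)/A}\big).\label{S3}
\end{align}
Implied constants may depend on $\theta$, $A$ and $q$. For $n\ge1$ and $|a|\le1$ we study
\begin{equation}\label{eq:S}
S=\sum_{\ell(m)\le n}a(m)\big(v(m)e^{\ell(m)-n}\big)^{1/2}f(m).
\end{equation}

\emph{Integers.} For a set of primes take $\ell(p)=\log p$, $v(p)=1/p$ and $n=\log x$. Then $S=x^{-1/2}\sum_{k\le x}a_kf(k)$. The set of all primes satisfies the assumptions with $\theta=1$.

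\emph{The HMC.} For each $k\le n$ take $M$ generators of size $k$ and weight $\theta/(kM)$. For $M$ large in terms of $n$, the assumptions hold with $A=2\theta+2$. Let $a(m)$ be the weight of the corresponding cycle type if $m$ is squarefree and $\ell(m)=n$, and $0$ otherwise. By the central limit theorem and Newton's identities, the $r$-th elementary symmetric function of the $M$ variables $f(p)/\sqrt M$ of size $k$ converges in law to $\cN_k^r/r!$, jointly in $r$ and $k$. Hence, as $M\to\infty$, the sum $S$ converges in law to $c_n(a)$. Its conditional second moment given the generators of size at most $t$ is a polynomial in the same symmetric functions and their conjugates, and it converges in law to $\sigma^2V_{n,t}(a)$.

Let $\cM(s,t]$ be the set of products of generators with sizes in $(s,t]$, including $1$. Put $\cM_t=\cM(0,t]$, and let $\cF_t$ be generated by the $f(p)$ with $\ell(p)\le t$. Since $\sum v(p)^2\ll1$, the quantity $Z(t)=\sum_{m\in\cM_t}v(m)$ satisfies
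\[
Z(t)\asymp\exp\Big(\sum_{\ell(p)\le t}v(p)\Big)\ll t^\theta\qquad(t\ge1).
\]

We say that weights $w_i\ge0$ at positions $u_i\in\mathbb R$ have \emph{density} $D$ if their total in any half-open interval of length one is at most $D$. Convolution with a finite measure multiplies the density by the mass of that measure. Let $t_0$ be a power of $2$ such that $4qv(p)\le1$ whenever $\ell(p)>t_0$. Let $t_0\le t<t'\le2t$. By \eqref{S1}, and by splitting one generator off each $b\neq1$,
\begin{equation}\label{eq:block}
\begin{gathered}
\text{the weights $(2q)^{\Omega(b)}v(b)$ at the positions $\ell(b)$, for $1\ne b\in\cM(t,t']$,}\\
\text{have total mass $O(1)$ and density $O(1/t)$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:crude}
Let $t\ge1$, and suppose $\|U_m\|_{S_{2q}}^2\le v(m)$ for $m\in\cM_t$. Then
\[
\Big(\E\Big\|\sum_{m\in\cM_t}f(m)U_m\Big\|_{S_{2q}}^{2q}\Big)^{1/q}\ll Z(t)\,t^{(q-1)\theta}.
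\]
\end{lemma}

\begin{proof}
Only $O(1)$ generators have $qv(p)>\frac12$. The triangle inequality removes them at the cost of a factor $\prod(1-\sqrt{v(p)})^{-2}\ll1$. For the others, Theorem \ref{thm:hyper} gives the bound $\prod(1-qv(p))^{-1}\ll\exp(q\sum_{\ell(p)\le t}v(p))$. Now use \eqref{S2}.
\end{proof}

\subsection{Vector-valued sums}

Conditional variances of $S$ are squared norms of sums of the following kind.

\begin{definition}
A \emph{$t$-sum of density $D$} is a finite sum
\[
\Phi=\sum_{m\in\cM_t}\sum_ia(m,i)\big(v(m)w_ie^{-|u_i+\ell(m)|/2}\big)^{1/2}f(m)\,e_i ,
\]
where $|a|\le1$, the vectors $e_i$ are orthonormal, and the weights $w_i$ at the positions $u_i$ have density $D$. We write $|\Phi|$ for its Euclidean norm.
\end{definition}

Clearly $\E|\Phi|^2\ll DZ(t)$. Put
\[
\tau=\max(1,q-1),\qquad\kappa=\frac{(q-1)(q\theta-1)}q .
\]
Let $t_0\le t<t'\le2t$, and let $\Phi$ be a $t'$-sum of density $D$. Write $\Phi=\sum_{b\in\cM(t,t']}f(b)\varphi_b$, so that $\varphi_b$ is a $t$-sum of density $v(b)D$. For $c\in\cM(t,t']$ let $\Phi_c$ be the concatenation of the vectors $\varphi_{cg}$, $g\in\cM(t,t']$. Let $\Gamma$ be the matrix with rows $\tau^{\Omega(c)/2}\Phi_c$, $c\ne1$. Finally, set
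\[
\Delta=|\Phi|^2-\E[|\Phi|^2\mid\cF_t],\qquad W=\sum_b(1+\tau)^{\Omega(b)}|\varphi_b|^2 .
\]

\begin{lemma}\label{lem:step}
In this situation,
\begin{equation}\label{eq:step}
\E[|\Delta|^q\mid\cF_t]^{1/q}\le\sqrt{2W}\,\|\Gamma\|_\op\qquad\text{and}\qquad\big(\E\|\Gamma\|_\op^{2q}\big)^{1/q}\ll DZ(t)\,t^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Factoring out greatest common divisors,
\[
\Delta=\sum_{(c,c')=1,\ cc'\ne1}f(c)\overline{f(c')}\,\langle\Phi_c,\Phi_{c'}\rangle .
\]
By \eqref{eq:weissler} and the symmetry between $c$ and $c'$,
\[
\E[|\Delta|^q\mid\cF_t]^{2/q}\le2\sum_{c'}\tau^{\Omega(c')}\sum_{c\ne1}\tau^{\Omega(c)}|\langle\Phi_c,\Phi_{c'}\rangle|^2\le2\|\Gamma\|_\op^2\sum_{c'}\tau^{\Omega(c')}|\Phi_{c'}|^2 .
\]
The last sum is at most $W$, because $\sum_{c'\mid b}\tau^{\Omega(c')}\le(1+\tau)^{\Omega(b)}$.

For the second bound, write $\Gamma=\sum_{m\in\cM_t}f(m)U_m$. The entry of $U_m$ in row $c$ and column $(g,i)$ has squared modulus at most
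\[
v(m)\cdot\tau^{\Omega(c)}v(c)\cdot v(g)w_i\cdot e^{-|\ell(c)+\ell(g)+u_i+\ell(m)|/2}.
\]
By \eqref{eq:block}, the row weights $\tau^{\Omega(c)}v(c)$ have mass $O(1)$ and density $O(1/t)$. The column weights $v(g)w_i$ have density $O(D)$. Hence $\|U_m\|_\HS^2\ll v(m)D$. Schur's test, with the square roots of these weights as test vectors, gives $\|U_m\|_\op^2\ll v(m)D/t$. Therefore
\[
\|U_m\|_{S_{2q}}^2\le\|U_m\|_\HS^{2/q}\|U_m\|_\op^{2-2/q}\ll v(m)D\,t^{-(q-1)/q}.
\]
Since $\|\Gamma\|_\op\le\|\Gamma\|_{S_{2q}}$, Lemma \ref{lem:crude} completes the proof.
\end{proof}

Define $\Lambda(t)=1$ if $q=1$ or $q\theta<1$. Otherwise put $\Lambda(t)=(\log2t)^2$ if $q\theta=1$, and $\Lambda(t)=t^\kappa$ if $q\theta>1$.

\begin{proposition}\label{prop:variance}
If $t\ge1$ is a power of $2$, every $t$-sum $\Phi$ of density $D$ satisfies $\big\||\Phi|^2\big\|_q\ll DZ(t)\Lambda(t)$.
\end{proposition}

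\begin{proof}
Let $K(t)$ be the supremum of $\||\Phi|^2\|_q/(DZ(t))$ over all $t$-sums. Lemma \ref{lem:crude}, applied to row vectors, gives $K(t)\ll t^{(q-1)\theta}$. This settles the cases $q=1$ and $t\le t_0$.

Let $t\ge t_0$, and let $\Phi$ be a $2t$-sum. Since $\E[|\Phi|^2\mid\cF_t]=\sum_b|\varphi_b|^2$, the $L^q$ norm of this conditional expectation is at most
\[
\sum_bv(b)DZ(t)K(t)=DZ(2t)K(t).
\]
Likewise $\|W\|_q\ll DZ(t)K(t)$, by \eqref{eq:block}. Lemma \ref{lem:step} and the Cauchy--Schwarz inequality give $\|\Delta\|_q\ll DZ(t)t^{\kappa/2}K(t)^{1/2}$. Thus $K(2t)\le K(t)+O(t^{\kappa/2}K(t)^{1/2})$, and so
\[
K(2t)^{1/2}\le K(t)^{1/2}+O(t^{\kappa/2}).
\]
Summing over the powers of $2$ gives the claim.
\end{proof}

\section{Moments}\label{sec:moments}

\begin{theorem}\label{thm:general}
For every $q\ge1$, the sum \eqref{eq:S} satisfies $\|S\|_{2q}^2\ll n^{\theta-1}\Lambda(n)$.
\end{theorem}

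\begin{proof}
For $t$ a power of $2$, let $S_t$ be the part of $S$ whose largest generator has size in $(t,2t]$. We use Rankin's trick. Keep only the generators of size at most $2t$, and give them the weights $v'(p)=v(p)e^{c\ell(p)/t}$, where $0<c\le\frac12$ is small in terms of $A$. By \eqref{S1} we have $\sum(v'(p)-v(p))\ll1$. So the new weights satisfy \eqref{S1}--\eqref{S3} with the same $\theta$ and a larger $A$, independent of $t$. We take $t_0$ for this larger value. If $m\in\cM_{2t}$ and $\ell(m)\le n$, then
\begin{equation}\label{eq:rankin}
v(m)e^{\ell(m)-n}\le e^{-cn/t}\,v'(m)\,e^{-|\ell(m)-n|/2}.
\end{equation}

For $t\ge t_0$ write $S_t=\sum_{1\ne b\in\cM(t,2t]}f(b)\psi_b$, where the $\psi_b$ are $\cF_t$-measurable. The scalar case of Theorem \ref{thm:hyper} gives
\[
\E[|S_t|^{2q}\mid\cF_t]\le|\Phi|^{2q},\qquad\Phi=(q^{\Omega(b)/2}\psi_b)_{b\ne1}.
\]
By \eqref{eq:rankin} and \eqref{eq:block}, $e^{cn/(2t)}\Phi$ is a $t$-sum of density $O(1/t)$ for the weights $v'$. Proposition \ref{prop:variance} yields
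\begin{equation}\label{eq:St}
\|S_t\|_{2q}^2\ll e^{-cn/t}\,t^{\theta-1}\Lambda(t).
\end{equation}
The terms with $m\in\cM_{t_0}$ have squared $L^{2q}$ norm $O(e^{-cn/t_0})$, by \eqref{eq:rankin} and Lemma \ref{lem:crude}. Now sum the square roots of these bounds over $t\le n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:hmcmom} and \ref{thm:majorant}]
Theorem \ref{thm:majorant} is Theorem \ref{thm:general} for the set of all primes. The upper bounds in Theorem \ref{thm:hmcmom} follow from Theorem \ref{thm:general} and Fatou's lemma as $M\to\infty$. If $q\theta<1$, the lower bound follows from $\E|c_n|^2=\binom{n+\theta-1}{n}\asymp n^{\theta-1}$.

Let $q\theta>1$, and put $\mu=\theta-1+\kappa=q\theta-2+1/q$. We must show that $\|c_n\|_{2q}^2\gg n^\mu$. Let $r=e^{-T/n}$, where $T\ge1$ is fixed and $n$ is large, and put $X=\sum_s|c_s|^2r^{2s}$. Let $F$ be the function in \eqref{eq:hmc}. On the circle $|z|=r^2$ we have $|F|^2\le X/(1-r^2)$ by Cauchy--Schwarz, and the mean of $|F|^2$ is at most $X$. On the same circle $\E|F(z)|^{2q}=(1-r^4)^{-q^2\theta}$. Hence
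\[
\E X^q\ge(1-r^2)^{q-1}(1-r^4)^{-q^2\theta},\qquad\text{so that}\qquad\|X\|_q\gg(n/T)^{\mu+1}.
\]
By the upper bound already proved, the terms of $X$ with $s\ge n/2$ have $L^q$ norm $O(e^{-T/2}n^{\mu+1})$. The constants here do not depend on $T$. Taking $T$ large, we get $\|\sum_{s<n/2}|c_s|^2\|_q\gg n^{\mu+1}$.

As observed in \cite{NPS}, $c_n$ equals $\sum_{s<n/2}\sqrt{\theta/(n-s)}\,\cN_{n-s}c_s$ plus a function of the $\cN_k$ with $k\le n/2$. Conditioning on these variables and applying Jensen's inequality gives
\[
\|c_n\|_{2q}^2\ge\frac\theta n\Big\|\sum_{s<n/2}|c_s|^2\Big\|_q\gg n^\mu. \qedhere
\]
\end{proof}

\section{Convergence to a Gaussian mixture}\label{sec:law}

Put $\sigma^2=n^{\theta-1}$ and $V_t=\sigma^{-2}\E[|S|^2\mid\cF_t]$. In this section and the next we take $q\le2$ in Lemma \ref{lem:step}, so that $\tau=1$. The variable $t$ runs through the powers of $2$.

\subsection{Approximation by a martingale}

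Fix a small $\eps>0$, and let $n$ be large in terms of $\eps$. Put $Y_h=\eps n(1+\eps^2)^h$, and cover $(\eps n,n]$ by $O_\eps(1)$ windows $(Y_h,Y_{h+1}]$. Let $S'$ consist of the terms of $S$ with $m=m'p$, where $\ell(p)\in(Y_h,Y_{h+1}]$ and $m'\in\cM_{Y_h}$ for some $h$. We claim that
\begin{equation}\label{eq:trunc}
\E|S-S'|^2\ll\eps\sigma^2 .
\end{equation}
The terms with $m\in\cM_{\eps n}$ satisfy this bound by \eqref{eq:St} with $q=1$. Every other missing term is divisible by a product $pp'$ of two generators from the same window. The weights $v(p)$ in one window have mass $O(\eps^2)$ and density $O(1/(\eps n))$. So the weights $v(pp')$ at the positions $\ell(pp')$, over all windows, have density $O(\eps/n)$. These terms therefore contribute $O(\eps Z(n)/n)$, which proves \eqref{eq:trunc}.

Write $S'=\sum_pf(p)\psi_p$, where $\psi_p$ is $\cF_{Y_h}$-measurable for $p$ in the $h$-th window. The vector $\Phi_h$ formed by the $\psi_p$ in this window is a $Y_h$-sum of density $O(1/Y_h)$. For $t'\le Y_h$, replace the factors $f(r)$, $r\in\cM(t',Y_h]$, by orthonormal vectors. This produces a $t'$-sum whose squared norm is $\E[|\Phi_h|^2\mid\cF_{t'}]$ and whose density $D$ satisfies
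\[
DZ(t')\ll Z(Y_h)/Y_h\ll_\eps\sigma^2 .
\]
For $t_0\le t<Y_h$, apply Lemma \ref{lem:step} to this sum with $t'=\min(2t,Y_h)$. Call the resulting objects $\Delta_{h,t}$ and $\Gamma_{h,t}$. Since $\E W\ll DZ(t)$, we have
\begin{equation}\label{eq:L1}
\E|\Delta_{h,t}|\ll_\eps\sigma\big(\E\|\Gamma_{h,t}\|_\op^2\big)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:clt}
Suppose that for each $\eps$ there are numbers $b_t$ with $\sum_tb_t<\infty$ such that $\E|\Delta_{h,t}|\le b_t\sigma^2$ for all $h$, all $t$ beyond a fixed value and all large $n$. Then for each $\lambda\in\C$,
\begin{equation}\label{eq:mixture}
\lim_{t\to\infty}\limsup_{n\to\infty}\Big|\E e^{i\re(\bar\lambda S/\sigma)}-\E e^{-|\lambda|^2V_t/4}\Big|=0 .
\end{equation}
The convergence is uniform over all generators and weights that satisfy these hypotheses with the same constants.
\end{proposition}

\begin{proof}
Divide $S$ by $\sigma$, and let $B=\sum_p|\psi_p|^2$. By orthogonality, $\E[B\mid\cF_t]=\E[|S'|^2\mid\cF_t]$ for $t\le\eps n$. Hence \eqref{eq:trunc} and the hypothesis give
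\[
\E|B-V_t|\ll\eps^{1/2}+O_\eps\Big(\sum_{s\ge t}b_s\Big).
\]
Lemma \ref{lem:crude} with $q=2$ gives $\E|\psi_p|^4\ll v(p)^2n^{O(1)}$. So $\sum_p\E|\psi_p|^4\to0$, by \eqref{S1} and \eqref{S3}. Put $\delta=\eps^{1/4}$. For $t$ large and then $n$ large, the event
\[
G=\big\{|B-V_t|\le\delta,\ \max_p|\psi_p|\le\delta,\ V_t\le1/\delta\big\}
\]
therefore has probability $1-O(\delta)$.

Order the generators by size. Stop the martingale $\sum f(p)\psi_p$ just before the first $p$ for which $|\psi_p|>\delta$ or $\sum_{p'\le p}|\psi_{p'}|^2>V_t+\delta$. If $V_t>1/\delta$, stop it at the start. Let $\tilde S$, $\tilde\psi_p$ and $\tilde B$ be the stopped quantities, so that $\sum|\tilde\psi_p|^4\le2\delta$.

Given the past, $e^{i\re(\bar\lambda f(p)\tilde\psi_p)}$ has mean $J_0(|\lambda\tilde\psi_p|)$, where $J_0$ is the Bessel function. For small $\delta$, the product of these means is
\[
\Pi=\exp\big(-|\lambda|^2\tilde B/4+O_\lambda(\delta)\big),
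\]
and $\E[e^{i\re(\bar\lambda\tilde S)}/\Pi\mid\cF_t]=1$. Put $R=e^{-|\lambda|^2V_t/4}/\Pi$. Then
\[
\E\big[e^{i\re(\bar\lambda\tilde S)}R\big]=\E e^{-|\lambda|^2V_t/4}.
\]
Since $\tilde B\le V_t+\delta$, we always have $R\ll_\lambda1$. On $G$ we have $\tilde S=S'$ and $R=1+O_\lambda(\delta)$. Together with \eqref{eq:trunc}, this bounds the difference in \eqref{eq:mixture} by $O_\lambda(\delta)$. Now let $\eps\to0$.
\end{proof}

If $\theta<1$, choose $1<q<\min(2,1/\theta)$, so that $\kappa<0$. By \eqref{eq:step} and \eqref{eq:L1}, the hypothesis of Proposition \ref{prop:clt} holds with $b_t\ll_\eps t^{\kappa/2}$, uniformly in the weights. Letting $M\to\infty$ in the HMC example proves the limit formula in Theorem \ref{thm:hmclaw}. Since $\E V_t\ll1$, the laws of the $V_t$ are tight. So \eqref{eq:mixture} implies that every subsequential limit of $S/\sigma$ has the form $\sqrt V\cZ$.

\subsection{When the variance is deterministic}

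Theorem \ref{thm:katai} follows from Theorem \ref{thm:general}, the preceding paragraph and the next lemma. In the lemma we put $a_k=0$ for $k>x$ and for $k\notin\cM$.

\begin{lemma}\label{lem:katai}
In the integer example, let $\theta\le1$. Suppose that \eqref{eq:mixture} holds and that $\E|S|^2/\sigma^2\to s^2$. Then $S/\sigma$ converges in law to $s\cZ$ if and only if, for all coprime $c\ne c'$,
\[
R(c,c'):=\frac1{x\sigma^2}\sum_ka_{ck}\overline{a_{c'k}}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
We have $V_t=\sum R(c,c')f(c)\overline{f(c')}$, summed over coprime $c,c'\in\cM_t$, and $R(1,1)\to s^2$. Theorem \ref{thm:general} with $q=1$ bounds the number of elements of $\cM$ up to $x/c$ by $O(x\sigma^2c^{-1/2})$. So $|R(c,c')|\ll(cc')^{-1/4}$, which is summable over $\cM_t\times\cM_t$. If the correlations tend to $0$, then $V_t\to s^2$ for each $t$, and \eqref{eq:mixture} gives the limit $s\cZ$.

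Conversely, suppose that the limit is $s\cZ$, and take $|\lambda|=2$ in \eqref{eq:mixture}. The mean of
\[
e^{-V_t}-e^{-s^2}+e^{-s^2}(V_t-s^2)
\]
then tends to $0$ as $x\to\infty$ and then $t\to\infty$. This expression is $\gg_s\min(|V_t-s^2|,|V_t-s^2|^2)$, so $\E|V_t-s^2|\to0$ in the same sense. Finally, $|R(c,c')|\le\E|V_t-s^2|$ for all large $t$.
\end{proof}

\section{The critical case}\label{sec:critical}

We use two standard facts. The first is the upper bound sieve. If $r\le y$ and $X/r\ge y^{1/2}$, an interval of length $X$ contains $O(X/(\phi(r)\log y))$ $y$-rough integers in any residue class modulo $r$. The second is Macaev's theorem \cite[Chapter III]{GK}. Triangular truncation is bounded on $S_p$, uniformly in the dimension and in $2\le p\le3$.

\begin{proof}[Proof of Theorem \ref{thm:critical} for $\gamma>\frac12$]
Here $\theta=\sigma=1$. Let $t=2^j=\log y$ with $j$ large. We will show that
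\begin{equation}\label{eq:goal}
\E\|\Gamma_{h,t}\|_\op^2\ll j^{-3}.
\end{equation}
By \eqref{eq:L1}, Proposition \ref{prop:clt} then applies with $b_t\ll_\eps j^{-3/2}$. Lemma \ref{lem:katai} and assumption (i) finish the proof.

Write $\Gamma_{h,t}=\sum_mf(m)U_m$, where $m$ is $y$-smooth. The rows of $U_m$ are indexed by the integers $c>1$ in $\cM(t,t']$. Its columns are indexed by triples $(g,r,p)$, where $g\in\cM(t,t']$, $r\in\cM(t',Y_h]$ and $p$ lies in the $h$-th window. Each triple is determined by the $y$-rough integer $w=grp>1$. The entries are $x^{-1/2}a_{mcw}\mathbf 1_{mcw\le x}$.

For $k\ge0$, let $U_{m,k}$ have the entries $x^{-1/2}a_{mcw}$ on the dyadic rectangles $(C,2C]\times(W,2W]$ with $2^{-k-1}<mCW/x\le2^{-k}$, and zeros elsewhere. Then $U_m$ is a triangular truncation of $\sum_kU_{m,k}$. For fixed $k$, the rectangles have disjoint rows and disjoint columns. The sieve and the bound $\sum_c1/c\ll1$ give
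\[
\|U_{m,k}\|_\HS^2\ll\frac{2^{-k}}{mt},\qquad\|U_{m,k}\|_\op^2\ll\frac{2^{-k}}{mt^2}.
\]
In particular $\|U_m\|_\HS^2\ll1/(mt)$. By assumption (ii), the $m$ that are not $j$-regular contribute a matrix whose squared Hilbert--Schmidt norm has mean $O(j^{-3})$.

Let $m$ be $j$-regular. If $2^{k+1}\le Q$, the bound for $\|U_{m,k}\|_\op^2$ improves by a factor $Q^{-2}$. Otherwise $2^{-k}\le2/Q$. In both cases
\[
\|U_{m,k}\|_\op^2\ll\frac{2^{-k/2}Q^{-1/2}}{mt^2}.
\]
Let $q=1+\delta\le\frac32$. Interpolate between the two norms, sum over $k$, and apply Macaev's theorem. Uniformly in $\delta$, this gives
\[
\|U_m\|_{S_{2q}}^2\ll\frac1{mt}\,(Q^{1/2}t)^{-\delta/q}.
\]
The sum of $q^{\Omega(m)}/m$ over $y$-smooth $m$ is $O(t^q)$, again uniformly. By Theorem \ref{thm:hyper}, the $j$-regular $m$ therefore contribute
\[
\ll t^{\delta}(Q^{1/2}t)^{-\delta/q}=\big(t^\delta Q^{-1/2}\big)^{\delta/q}
\]
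to \eqref{eq:goal}. Choose $\delta$ so that $t^\delta=Q^{1/4}$, that is, $\delta=j^{\gamma-1}/(4\log2)$. The bound becomes $\exp(-cj^{2\gamma-1})$ for some $c>0$, and this proves \eqref{eq:goal}.
\end{proof}

\section{Additive twists}\label{sec:twists}

We measure the distance from $\alpha$ to the rationals at scale $X$ by
\[
\rho(\alpha,X)=\min_{r\ge1}\big(r+X\|r\alpha\|\big).
\]

\subsection{The bilinear estimate}

The following estimate loses no logarithm. It is in the spirit of Montgomery and Vaughan \cite{MV}.

\begin{lemma}\label{lem:bilinear}
Let $y$ be large, $C,W\ge y/2$ and $1\le R\le\log y$. Suppose that $\rho(\xi,CW)\ge R$. Then the matrix $(e(\xi cw))$, indexed by the $y$-rough $c\in(C,2C]$ and $w\in(W,2W]$, has operator norm $O(R^{-1/3}\sqrt{CW}/\log y)$.
\end{lemma}

\begin{proof}
Put $P=(\log y)^{10}$. By Dirichlet's theorem, $\xi=b/r+\lambda$ with $(b,r)=1$, $r\le CW/P$ and $|\lambda|\le P/(rCW)$.

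Suppose that $r>P$. Split $(C,2C]$ into $O(C/r+1)$ intervals of length at most $r/2$. On each of them the points $\xi c$ are $1/(2r)$-separated modulo $1$. The large sieve bounds the squared norm by $O((C/r+1)(W+r))=O(CW/P)$, which is enough.

Suppose that $r\le P$, and put $H=\lceil P^2\rceil$. Split each of the two ranges into $H$ equal intervals, and split these into residue classes modulo $r$. In the phase $\lambda cw$, replace $c$ and $w$ by the left endpoints of their intervals. This changes the norm by $O(\sqrt{CW}/P)$ and makes the matrix constant on cells. By the sieve, the new norm is
\[
\ll\frac{\sqrt{CW}}{H\phi(r)\log y}\;\big\|(e(bkk'/r))_{k,k'\bmod r}\big\|_\op\;\big\|(e(\omega ii'))_{0\le i,i'<H}\big\|_\op,\qquad\omega=\frac{\lambda CW}{H^2}.
\]
The first of these norms is $\sqrt r$. Since $|\omega|H\le1/P$, the large sieve and the trivial bound show that the second is $O(H(1+|\lambda|CW)^{-1/2})$. Finally, $\sqrt r/\phi(r)\ll r^{-1/3}$ and $r(1+|\lambda|CW)\ge R$.
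\end{proof}

\begin{proposition}\label{prop:regular}
Let $0<\gamma<\gamma'<1$. Let $\alpha$, which may depend on $x$, satisfy $\rho(\alpha,x)\ge\exp((\log\log x)^{\gamma'})$ for all large $x$. Then $a_k=e(k\alpha)$ satisfies (i) and (ii) of Theorem \ref{thm:critical}, with the exponent $\gamma$ and with $s=1$.
\end{proposition}

\begin{proof}
The correlations in (i) are geometric sums. For large $x$ they are $O(1/\|(c-c')\alpha\|)=O(x/\rho(\alpha,x))$.

For (ii), let $j$ be large. If $\rho(m\alpha,x/m)\ge Q^5$, then $\rho(m\alpha,CW)\ge Q^4$ whenever $mCW\ge x/Q$. In that case $m$ is $j$-regular, by Lemma \ref{lem:bilinear}. Also, every $m>4x/y^2$ is vacuously $j$-regular. So an irregular $m$ satisfies $m\le4x/y^2$ and $\|mr\alpha\|\le Q^5m/x$ for some $r\le Q^5$. In particular we may assume that $2^j\le\log x$.

Fix such an $r$, and fix $1\le M\le4x/y^2$. Put $\eta=Q^5M/x$ and $\delta=Q^{-6}$, so that $\eta\le\delta/8$. Suppose that more than $\delta M$ integers $m\in[1,M]$ satisfy $\|mr\alpha\|\le\eta$. Counting $m=0$ as well, two solutions differ by some $d\le1/\delta$, and then $\zeta:=\|dr\alpha\|\le2\eta$.

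Along a residue class modulo $d$, the points $mr\alpha$ move in steps of length $\zeta$. If $\zeta>0$, each class therefore contains at most $(4\eta/\zeta)(M\zeta/d+2)$ solutions. So $\delta M\le4\eta M+8d\eta/\zeta$. In every case we conclude that $\zeta\le16\eta/(\delta^2M)$. This gives $\rho(\alpha,x)\le17Q^{17}$, which contradicts the hypothesis for large $x$.

Summing over $r$, we find at most $M/Q$ irregular integers up to any $M$. Those up to $y^j$ contribute $O(jQ^{-1}\log y)$ to the sum in (ii). By Rankin's trick, all $y$-smooth $m>y^j$ together contribute $O(e^{-j}\log y)$.
\end{proof}

\subsection{Sharpness}

Let $F_y(s)=\prod_{p\le y}(1-f(p)p^{-s})^{-1}$. We need the following estimate of Harper \cite[Section 4]{H20}. Uniformly for $\frac23\le q\le1$ and large $y$,
\begin{equation}\label{eq:harper}
\E\Big(\frac1{\log y}\int_{-1/2}^{1/2}|F_y(\tfrac12+iu)|^2du\Big)^q\ll\big(1+(1-q)\sqrt{\log\log y}\big)^{-q}.
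\end{equation}
The reduction to Euler products in the next proof follows his method.

\begin{proposition}\label{prop:fail}
Let $r=r(x)$ be a prime with $r\to\infty$ and $\log r=o(\sqrt{\log\log x})$, and let $r\nmid b$. Then $\E|S_{b/r}(x)|\to0$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$ and put $y=x^\delta$. Write $k=mw$, where $m$ is $y$-smooth and $w$ is $y$-rough. There are $O(\delta x)$ integers $k\le x$ with $r\mid m$ or $w=1$, and we discard them. Given the $f(p)$ with $p\le y$, the remaining part of $\sum_{k\le x}f(k)e(bk/r)$ has variance
\[
V=\sum_{1<w\le x}|T(x/w,w)|^2,\qquad T(z,h)=\sum_{m\le z,\ r\nmid m}f(m)e(bmh/r).
\]
For $0\le s\le\delta$, the sum over $w$ of $\E|T(e^sx/w,w)-T(x/w,w)|^2$ is at most the number of integers in $(x,e^\delta x]$. Averaging over $s$, we get $V\le2V'+2V''$, where $\E V''\ll\delta x$ and
\[
V'=\frac1\delta\int_1^\infty\sum_{\substack{w>1\\x/z\le w\le e^\delta x/z}}|T(z,w)|^2\,\frac{dz}z .
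\]
By the sieve, the inner sum has $O(\delta x/(zr\log y))$ terms in each class modulo $r$. Expand $e(bmh/r)$ in Dirichlet characters. Since Gauss sums have modulus at most $\sqrt r$,
\[
\sum_{h=1}^{r-1}|T(z,h)|^2\ll\sum_{\chi\bmod r}\Big|\sum_{m\le z}f(m)\chi(m)\Big|^2 .
\]
Parseval's identity now gives
\[
\frac{V'}x\ll\frac1r\sum_{\chi\bmod r}I_\chi,\qquad I_\chi=\frac1{\log y}\int_{\mathbb R}\prod_{p\le y}\Big|1-\frac{f(p)\chi(p)}{p^{1/2+iu}}\Big|^{-2}\frac{du}{1+u^2}.
\]
Apart from a bounded factor at the prime $r$, this Euler product has the law of $|F_y(\frac12+iu)|^2$, which is invariant under translation in $u$. Splitting the integral into unit intervals shows that $\E I_\chi^q$ obeys the bound \eqref{eq:harper}. Take $q=1-1/\log r$. By subadditivity of $u\mapsto u^q$,
\[
\E(V'/x)^q\ll r^{1-q}\Big(\frac{\log r}{\sqrt{\log\log y}}\Big)^q\longrightarrow0 .
\]
Hence $\limsup\E|S_{b/r}(x)|\ll\sqrt\delta$, and $\delta$ is arbitrary.
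\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:critical} fails for $\gamma<\frac12$]
Choose $\gamma<\gamma'<\frac12$, and let $r$ be the least prime above $\exp((\log\log x)^{\gamma'})$. Then $\rho(1/r,x)\ge r$ for large $x$. By Proposition \ref{prop:regular}, the weights $e(k/r)$ satisfy (i) and (ii) with $s=1$. By Proposition \ref{prop:fail}, the normalized sum tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dioph}]
For (a) we may assume that $\eta<1$. Choose $\frac12<\gamma<\gamma'<1/(2-\eta)$. For $r\le\exp((\log\log x)^{\gamma'})$, the hypothesis and the irrationality of $\alpha$ give $\|r\alpha\|\ge x^{-o(1)}$. So $\rho(\alpha,x)\ge\exp((\log\log x)^{\gamma'})$ for large $x$. Now apply Proposition \ref{prop:regular} and Theorem \ref{thm:critical}.

For (b), let $r$ be one of the given primes, and let $b$ be the integer nearest to $r\alpha$. For large $r$ we have $r\nmid b$. Define $x$ by $\log\log x=(\log r)^{2+\eta/2}$. Then $x|\alpha-b/r|\to0$, so $\|S_\alpha(x)-S_{b/r}(x)\|_2\to0$. Since $\log r=o(\sqrt{\log\log x})$, Proposition \ref{prop:fail} applies.
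\end{proof}

\begin{remark}
The exponent $2$ in Theorem \ref{thm:dioph}(a) cannot be increased. Put $E(r)=\exp(\exp((\log r)^{2+\eta}))$. By the Siegel--Walfisz theorem, we can build a continued fraction whose denominators $r_k$ are eventually prime and satisfy $E(r_k)\le r_{k+1}\le2E(r_k)$. The resulting $\alpha$ satisfies the hypothesis of (b), and also $\|r\alpha\|\ge1/(4E(r))$ for all large $r$.
\end{remark}

\end{document}
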